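\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\title{Optimal delocalization of eigenvectors of Ramanujan graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $v$ be a unit eigenvector of a $(d+1)$-regular Ramanujan graph on $n$ vertices, with eigenvalue bounded away from $0$ and $\pm2\sqrt d$. We prove that every set of $n^\alpha$ vertices carries at most $\alpha+o(1)$ of the $\ell_2^2$ mass of $v$, and that the entropy of $v$ is at least $(\frac12-o(1))\log n$. No assumption on short cycles is needed. For every $d\ge2$ we construct Ramanujan graphs attaining both bounds. Thus the complete localization that Alon, Ganguly and Srivastava \cite{AGS} found in near-Ramanujan graphs is impossible at the Ramanujan bound, while a weaker form of scarring survives. We also show that the only possible singular spectrum of an infinite Ramanujan graph is an eigenvalue at $0$. The main tool is a flow with almost nonnegative divergence, built from the eigenvector and from counts of nonbacktracking walks.
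\end{abstract}

\section{Introduction}
How much of an eigenvector of a large regular graph can sit on a small set of vertices? The general answers known for deterministic graphs assume that there are few short cycles. The first is due to Brooks and Lindenstrauss, and we quote it in the sharper form found by Ganguly and Srivastava. Throughout, $d\ge2$, graphs are simple, vectors are real, $A$ is the adjacency matrix, and $\|v_S\|_2^2=\sum_{x\in S}v(x)^2$.

\begin{theorem}[\cite{BL,GS}]\label{thm:gs}
Let $v$ be a unit eigenvector of a $(d+1)$-regular graph of girth $g$. If $\|v_S\|_2^2\ge\gamma$, then $|S|\ge \gamma d^{\gamma g/4}/(2d^2)$.
\end{theorem}

A graph on $n$ vertices has $g\le 2\log_dn+O(1)$, so this bound is at best of order $n^{\gamma/2}$. For the bipartite Ramanujan graphs of \cite{LPS} it is of order $n^{\gamma/3}$.

Strong expansion seemed not to help. Alon, Ganguly and Srivastava \cite{AGS} built graphs of logarithmic girth, with nontrivial eigenvalues at most $2.122\sqrt d$, which have eigenvectors supported on $O(n^\alpha)$ vertices for any given $\alpha\in(0,1/6)$. The corresponding eigenvalues are dense in $(-2\sqrt d,2\sqrt d)$. Kamber and Kaufman \cite{KK} then found Ramanujan graphs with an eigenvector supported on $O(\sqrt n)$ vertices, by a method limited to the eigenvalue $0$.

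Here we show that at nonzero eigenvalues the Ramanujan property alone forces delocalization. The result goes beyond Theorem \ref{thm:gs} in three respects: (1) it has no hypothesis on cycles, (2) it gives $|S|\ge n^{\gamma-o(1)}$, and (3) this exponent is optimal in every degree.

Fix a compact set
$$I\subset(-2\sqrt d,2\sqrt d)\setminus\{0\}.$$
All constants $c,C>0$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $d$ and $I$. We write $\lambda_2$ for the second largest eigenvalue of $A$. The \emph{profile} of a unit vector $v$ on $n$ vertices is
$$\Pi_v(\alpha):=\max_{|S|\le n^\alpha}\|v_S\|_2^2,\qquad 0\le\alpha\le1.$$

\begin{theorem}\label{thm:main}
Let $G$ be a $(d+1)$-regular graph on $n$ vertices with $\lambda_2\le2\sqrt d+\eps$, where $\eps\ge0$, and put $\zeta=(\log n)^{-1/4}+\eps\log n$. Every unit eigenvector $v$ with eigenvalue in $I$ has the following properties.
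\begin{enumerate}
\item For every nonempty set of vertices $S$,
$$\|v_S\|_2^2\le\frac{\log|S|}{\log n}+C\zeta .$$
\item The entropy $-\sum_xv(x)^2\log v(x)^2$ is at least $(\frac12-C\zeta)\log n$.
\end{enumerate}
Moreover, along any sequence of such pairs $(G,v)$ with $\zeta\to0$, every pointwise limit of the profiles $\Pi_v$ is a convex function on $[0,1]$ vanishing at $0$.
\end{theorem}

The case $\eps=0$ covers all Ramanujan graphs, bipartite or not. By \cite{KK}, the eigenvalue $0$ has to be excluded. The next theorem shows that the bounds cannot be improved.

\begin{theorem}[Extremal Ramanujan Graphs]\label{thm:sharp}
For every $d\ge2$, every nonzero $\lambda\in(-2\sqrt d,2\sqrt d)$ and every $\beta\in[0,1)$, there is a sequence of $(d+1)$-regular bipartite Ramanujan graphs with $n\to\infty$, having unit eigenvectors $v$ whose eigenvalues tend to $\lambda$ and which satisfy
$$\Pi_v(\alpha)\longrightarrow\frac{\max(\alpha-\beta,0)}{1-\beta}\qquad\text{for all }\alpha\in[0,1].$$
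For $\beta=0$ the entropy of $v$ is $(\frac12+o(1))\log n$.
\end{theorem}

These functions, together with their limit as $\beta\to1$, are exactly the extreme points of the set of profiles permitted by Theorem \ref{thm:main}.

For very small sets we have an estimate with no additive error, which also applies to approximate eigenvectors. An infinite connected $(d+1)$-regular graph is called Ramanujan if $\|A\|=2\sqrt d$.

\begin{theorem}[Approximate Eigenvectors]\label{thm:quasi}
Let $G$ be as in Theorem \ref{thm:main}, or an infinite Ramanujan graph, in which case put $n=\infty$ and $\eps=0$. Let $u$ be a unit vector, let $\lambda\in I$, and put $\Psi=1/\log n+\eps+\|Au-\lambda u\|_2$. Then for every finite nonempty $S$ and every $p>2$,
$$\|u_S\|_2^2\le C\Psi\log(2|S|)\qquad\text{and}\qquad\|u\|_p^2\le C_p\Psi .$$
\end{theorem}

In particular, eigenvectors of finite Ramanujan graphs with eigenvalue in $I$ have $\|v\|_\infty\le\|v\|_p=O_p(1/\sqrt{\log n})$. Brooks and Le Masson \cite{BLM} proved such a bound under a condition on short cycles, which their argument requires for Ramanujan graphs too.

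\begin{theorem}[Infinite Graphs]\label{thm:ac}
The spectrum of every infinite $(d+1)$-regular Ramanujan graph is purely absolutely continuous, apart from a possible eigenvalue at $0$.
\end{theorem}

\begin{remark}[The Spectral Edges]\label{rem:edge}
Our constants deteriorate as $I$ approaches $\pm2\sqrt d$, and we do not determine the optimal profile there. A qualitative statement does include the edges: if $n\to\infty$ and $\lambda_2\le2\sqrt d+o(1)$, then $\|v\|_\infty\to0$ for all unit eigenvectors whose eigenvalues are bounded away from $0$.
\end{remark}

\subsection{Consequences for Quantum Ergodicity}
Large Ramanujan graphs look like the tree around most vertices \cite{AGV}. For expanders with this property, the quantum ergodicity theorem of Anantharaman and Le Masson \cite{ALM} says that most eigenvectors are equidistributed against any given test function. Exceptional eigenvectors, known as scars, are the subject of quantum unique ergodicity.

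Theorems \ref{thm:main} and \ref{thm:sharp} determine how strong a scar on a Ramanujan graph can be. A set of $n^{o(1)}$ vertices carries no mass in the limit, and a set of $n^{\alpha}$ vertices with $\alpha<1$ cannot carry all of it. On the other hand, the eigenvectors in Theorem \ref{thm:sharp} have mass $1-o(1)$ on $o(n)$ vertices, so even optimal expansion does not imply unique ergodicity. We do not control the girth of those examples. The constant $\frac12$ in our entropy bound parallels the half-delocalization theorem of Anantharaman and Nonnenmacher \cite{AN}, although their entropy is a dynamical one.

\subsection{Techniques and Nonbacktracking Walks}
On a tree, a solution of $Au=\lambda u$ has a flux through spheres which does not decrease with the radius. The mass on consecutive spheres is comparable to this flux, so it cannot decay. In a graph with cycles, outgoing waves can meet and cancel, as they do at the glued leaves in \cite{GS,AGS}. We show that the Ramanujan bound prevents this from happening inside a small set. There are three steps.
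\begin{enumerate}
\item (Weights, Section \ref{sec:walks}.) Nonbacktracking walks confined to a small set grow at rate at most about $\sqrt d$. Counting them gives a positive weight on each directed edge, and the ratio of the two weights on an edge serves as a radial coordinate.
\item (The flow, Section \ref{sec:flow}.) From these ratios we build a flow that is quadratic in $u$ and has bounded coefficients. Its divergence is almost nonnegative, and is small only where $u$ looks like a radial wave on a tree. The hypothesis $\lambda\ne0$ is used once, to control $u$ on a certain independent set.
\item (Level sets, Section \ref{sec:levels}.) The flux out of the set where $u^2\gtrsim e^{-t}$ is then almost increasing in $t$. It is also, approximately and up to a constant factor, the derivative of the mass of that set. This gives convexity.
\end{enumerate}
The growth bound in step (1) is known in essence. It is closely related to Kahale's expansion bounds \cite{Ka}, and a version appears in \cite{HMMP}. Cycles in infinite Ramanujan graphs were studied through nonbacktracking walks in \cite{LP}. The passage from $u$ to an eigenfunction of the nonbacktracking operator is standard \cite{An,AS}, and the use of a flow with signed divergence is modelled on the inequalities of Morawetz \cite{Mo}. The extremal graphs of Section \ref{sec:construction} combine the radial eigenvectors of \cite{GS,AGS} with the Ramanujan coverings of Hall, Puder and Sawin \cite{HPS}.

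\section{Nonbacktracking walks in small sets}\label{sec:walks}
Let $G=(V,E)$ be $(d+1)$-regular and let $\Omega\subset V$ be finite. On the directed edges having at least one endpoint in $\Omega$, define
$$(B_\Omega W)(x,y)=\one[y\in\Omega]\sum_{z\sim y,\ z\ne x}W(y,z).$$
Let $\rho(\Omega)$ be the spectral radius of $B_\Omega$. The following lemma is the only place where the proofs of Theorems \ref{thm:main} and \ref{thm:quasi} use the spectral hypothesis.

\begin{lemma}\label{lem:growth}
Let $G,n,\eps$ be as in Theorem \ref{thm:quasi}. If $\Delta$ exceeds a suitable constant and $|\Omega|\le(d+2)ne^{-\Delta}$, then
$$\rho(\Omega)<\sqrt d\,\exp\Big(\sqrt\eps+C\frac{\log\Delta}{\Delta}\Big).$$
\end{lemma}
\begin{proof}
Choose an odd $k$ with $\Delta/\log d\le k\le\Delta/\log d+2$, so that $|\Omega|/n\le d^{-k/2}$. Let $A_k(x,y)$ be the number of nonbacktracking walks of length $k$ from $x$ to $y$. It is well known (see \cite{ABLS}) that $A_k=d^{k/2}Q(A/2\sqrt d)$, where $Q=U_k-U_{k-2}/d$ and the $U_j$ are the Chebyshev polynomials of the second kind.

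We have $|Q|\le2(k+1)$ on $[-1,1]$, and $0\le Q(\cosh s)\le(k+1)e^{ks}$ for $s\ge0$. Since $Q$ is odd, $Q\le0$ on $(-\infty,-1]$. Also $2\sqrt d\cosh s\le2\sqrt d+\eps$ implies $s\le\sqrt\eps$. If $G$ is finite, $A_k$ has eigenvalue $(d+1)d^{k-1}\le2d^k$ on the constants. So every unit vector $h$ supported in $\Omega$ satisfies
$$\langle h,A_kh\rangle\le2(k+1)d^{k/2}e^{k\sqrt\eps}+2d^k|\Omega|/n\le(2k+4)d^{k/2}e^{k\sqrt\eps}.$$
The restriction of $A_k$ to $\Omega\times\Omega$ is symmetric with nonnegative entries, so this bounds its norm. The entry of $B_\Omega^{k+1}$ at $((x,y),(x',y'))$ is at most $A_k(y,x')\one[y,x'\in\Omega]$. Therefore
$$\rho(\Omega)^{k+1}\le\|B_\Omega^{k+1}\|\le(d+1)(2k+4)d^{k/2}e^{k\sqrt\eps}.\qedhere$$
\end{proof}

We now introduce the weights. Let $\eta>0$ be small. Its value will be fixed in the proof of Proposition \ref{prop:flow}, and \emph{until then no constant depends on $\eta$}. Suppose that
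\begin{equation}\label{eq:param}
\delta=\eta^3,\qquad0<\sigma\le\sigma_0:=\eta^2,\qquad\rho(\Omega)<\mu:=\sqrt d\,e^\sigma .
\end{equation}
Put $W=\sum_{j\ge0}\mu^{-j}B_\Omega^j\one$, so that $W\ge1$, and let
$$p(x,y)=W(x,y)/W(y,x).$$
A directed edge $(x,y)$ is \emph{steep} if $p(x,y)\le\eta$. An edge meeting $\Omega$ is \emph{neutral} if neither of its orientations is steep, that is, if $\eta<p<1/\eta$.

When a vertex $y\in\Omega$ is under discussion, we call its neighbors $z_0,\dots,z_d$ and write $W_i=W(y,z_i)$ and $p_i=p(y,z_i)$. By definition,
\begin{equation}\label{eq:W}
W(z_k,y)=1+\mu^{-1}\sum_{i\ne k}W_i .
\end{equation}
We say that $y$ is \emph{balanced} if $\min_iW_i\ge\frac45\max_iW_i$.

\begin{lemma}\label{lem:weights}
Let $y\in\Omega$.
\begin{enumerate}
\item Suppose $(z_0,y)$ is steep. Put $P=p(z_0,y)$ and $x_i=W_i/(W_1+\dots+W_d)$. Then
\begin{equation}\label{eq:children}
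p_i\le\frac{\mu^2Px_i}{1+\mu P(1-x_i)}\le\mu^2P\qquad(1\le i\le d).
\end{equation}
In particular, no other steep edge enters $y$.
\item If $y$ is balanced, then all edges at $y$ are neutral and no neighbor of $y$ is balanced.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w=W_1+\dots+W_d$. By \eqref{eq:W}, $W_0\ge w/(\mu P)$ and $p_i\le\mu W_i/(W_0+w-W_i)$. These give \eqref{eq:children}, and hence $p_i\le\mu^2\eta<1$.

If $y$ is balanced, \eqref{eq:W} and $W\ge1$ give $\frac45\sqrt d\,e^{-\sigma}W_k\le W(z_k,y)\le CW_k$. As $\frac45\sqrt2>1$, we get $1/C\le p(y,z)<1$ for every neighbor $z$, provided $\eta$ is small. So the edge is neutral. Since $p(z,y)>1$, the vertex $z$ cannot be balanced.
\end{proof}

In case (1) we call $z_0$ the \emph{parent} of $y$, and set
$$P(y)=P,\qquad g(y)=\Big(\frac{P}{P+\delta}\Big)^2 .$$
For every other vertex of $G$, including those outside $\Omega$, we set $g=1$. We record two consequences of \eqref{eq:children}:
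\begin{align}
&g\ge1/4\ \text{ at both endpoints of a neutral edge;}\label{eq:g1}\\
&g(y)\ge P(y)^2\ \text{ and }\ g(z_0)\ge cP(y)^2\ \text{ if $y$ has parent $z_0$.}\label{eq:g2}
\end{align}
Indeed, a vertex with a parent and a neutral edge has $P>\eta/\mu^2\ge\delta$. For \eqref{eq:g2}, use $P+\delta\le1$, and note that $P(y)\le\mu^2P(z_0)$ when $z_0$ has a parent of its own.

\section{The flow}\label{sec:flow}
Let $\lambda=2\sqrt d\cos\theta\in I$ and $\Gamma=e^{\mathrm i\theta}/\sqrt d$. For $u:V\to\R$ define
$$M(y)=u(y)^2+\sum_{z\sim y}u(z)^2,\qquad q(x,y)=|u(y)-\Gamma u(x)|^2=u(y)^2-\frac\lambda du(x)u(y)+\frac{u(x)^2}d .$$
Since $|\sin\theta|\ge c$, we have $q(x,y)\asymp u(x)^2+u(y)^2$. A \emph{flow} is a real function $J$ on directed edges with $J(x,y)=-J(y,x)$. Its divergence is $\dv J(y)=\sum_{z\sim y}J(y,z)$.

\begin{prop}\label{prop:flow}
There are constants $\sigma_0>0$ and $C_0,C_1\ge1$ with the following property. Let $\Omega$ be finite with $\rho(\Omega)<\sqrt d\,e^\sigma$, where $0<\sigma\le\sigma_0$. Let $u:V\to\R$ and $r=Au-\lambda u$. Then there is a flow $J$ with
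$$|J(x,y)|\le C_0\big(u(x)^2+u(y)^2\big)$$
such that for every $y\in\Omega$,
$$D(y):=\dv J(y)+C_1\Big(\sigma^2M(y)+|r(y)|\sqrt{M(y)}\Big)\ge0 .$$
Moreover, writing $D=D(y)$ and $M=M(y)$, the neighbors of $y$ can be ordered so that for $1\le i\le d$,
\begin{equation}\label{eq:wave}
\begin{gathered}
J(z_0,y)=q(z_0,y)+O(\sqrt{DM}),\qquad J(y,z_i)=\frac{q(z_0,y)}d+O(\sqrt{DM}),\\
u(z_i)=\frac{\lambda u(y)-u(z_0)}d+O(\sqrt D).
\end{gathered}
\end{equation}
\end{prop}

Our first approximation to $J$ is the flow $J_0$, on the edges meeting $\Omega$, given by
$$J_0(x,y)=\frac{q(x,y)}{p(x,y)+\delta}\ \text{ if $(x,y)$ is steep},\qquad
J_0(x,y)=\frac{q(x,y)}{p(x,y)}-\frac{q(y,x)}{p(y,x)}\ \text{ if $xy$ is neutral}.$$
On reversed steep edges it is determined by antisymmetry. The errors in the next two lemmas involve the neutral edges, through
$$N(y)=\sum_{z:\ yz\text{ neutral}}\big(u(y)^2+u(z)^2\big).$$
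At a vertex $y$ put $f_i=u(z_i)-\Gamma u(y)$, so that $q(y,z_i)=|f_i|^2$. All the $f_i$ have the same imaginary part, which has absolute value $\asymp|u(y)|$. If $r(y)=0$, then $\lambda-d\Gamma=1/\Gamma$ gives $\sum_{i\ne k}f_i=(u(y)-\Gamma u(z_k))/\Gamma$, and hence
\begin{equation}\label{eq:nb}
q(z_k,y)=\frac1d\Big|\sum_{i\ne k}f_i\Big|^2 .
\end{equation}

Suppose first that $y$ has a parent $z_0$. In the notation of Lemma \ref{lem:weights}, define for $1\le i\le d$
$$b_i=\delta+\frac{\mu^2Px_i}{1+\mu P(1-x_i)},\qquad b=\sum_{i=1}^db_i,\qquad F=\sum_{i=1}^df_i,\qquad e_i=f_i-\frac{b_i}bF .$$

\begin{lemma}[Vertices with a Parent]\label{lem:parent}
If $y$ has a parent and $r(y)=0$, then
$$\dv J_0(y)\ge c\,g(y)u(y)^2+\frac12\sum_{i=1}^d|e_i|^2-C\eta N(y)-C\delta^{-2}\sigma PM(y).$$
\end{lemma}
\begin{proof}
For small $\eta$ we have $\mu P\le1$, $p_i+\delta\le b_i\le1$ and $b\asymp P+\delta$. If $(y,z_i)$ is steep, then $J_0(y,z_i)\ge|f_i|^2/b_i$. If it is neutral, the same holds up to the error $p_iq(z_i,y)\le\mu^2\eta\,q(z_i,y)$. Now
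$$\sum_i\frac{|f_i|^2}{b_i}=\frac{|F|^2}b+\sum_i\frac{|e_i|^2}{b_i},$$
and $|F|^2=d\,q(z_0,y)$ by \eqref{eq:nb}. Therefore
$$\dv J_0(y)\ge\kappa\,q(z_0,y)+\sum_i|e_i|^2-C\eta N(y),\qquad\kappa:=\frac db-\frac1{P+\delta}.$$
The inequality $1/(1+s)\le1-s/2$ on $[0,1]$ gives $b\le d\delta+\mu^2P-\frac12\mu^3P^2\sum_ix_i(1-x_i)$. Since $\mu^2-d=O(\sigma)$,
$$\kappa=\frac{d(P+\delta)-b}{b(P+\delta)}\ge c\,g(y)\sum_ix_i(1-x_i)-C\delta^{-2}\sigma P .$$
If all $x_i\le3/4$, then $\sum_ix_i(1-x_i)\ge1/4$, and the lemma follows from $q(z_0,y)\ge cu(y)^2$.

Otherwise we may assume $x_1>3/4$ and $x_2<1/4$. Then $b_1-b_2\ge\mu^2P(\frac35-\frac14)\ge P/2$. As $f_1$ and $f_2$ have equal imaginary parts,
$$|\im(e_1-e_2)|=\frac{b_1-b_2}b\,|\im F|\ge c\sqrt{g(y)}\,|u(y)| .$$
So half of $\sum_i|e_i|^2$ supplies the term $c\,g(y)u(y)^2$.
\end{proof}

\begin{lemma}[Vertices without a Parent]\label{lem:noparent}
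If $y\in\Omega$ has no parent and $r(y)=0$, then
$$\dv J_0(y)\ge c\,u(y)^2\,\one[y\text{ is not balanced}]-C\eta N(y).$$
\end{lemma}
\begin{proof}
Let $w=W_0+\dots+W_d$ and $\pi_i=\mu W_i/(w-W_i)$, so that $p_i\le\pi_i$ by \eqref{eq:W}. Let $\mathcal N$ be the set of $k$ for which $yz_k$ is neutral. For all other $k$ the edge $(y,z_k)$ is steep. Define two quadratic forms on $\R^{d+1}$:
$$\Out(h)=\sum_i\frac{h_i^2}{\pi_i+\delta},\qquad\In(h)=\frac1d\sum_{k\in\mathcal N}p_k\Big(\sum_{i\ne k}h_i\Big)^2 .$$
By \eqref{eq:nb}, and since $p_k<1/\eta$ for $k\in\mathcal N$,
\begin{equation}\label{eq:split}
\begin{gathered}
\dv J_0(y)\ge(\Out-\In)(\re f)+(\Out-\In)(\im f),\\
\In(\re f)+\In(\im f)\le CN(y)/\eta .
\end{gathered}
\end{equation}

Cauchy--Schwarz gives $(\sum_{i\ne k}h_i)^2\le(w-W_k)\sum_{i\ne k}h_i^2/W_i$, and so
$$\In(h)\le\frac\mu d\sum_kW_k\sum_{i\ne k}\frac{h_i^2}{W_i}=e^{2\sigma}\sum_i\frac{h_i^2}{\pi_i}.$$
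We also have the crude bound $\In(h)\le(C/\eta)\sum_ih_i^2$. Write $h=h'+h''$ with $h_i'=\pi_ih_i/(\pi_i+\delta)$, so that $\Out(h)=\sum_i(h_i')^2/\pi_i+\sum_i(h_i'')^2/\delta$. Apply the first bound to $h'$ and the second to $h''$. The triangle inequality for $\sqrt{\In}$ and Cauchy--Schwarz yield
$$\In(h)\le(e^{2\sigma}+C\delta/\eta)\Out(h)\le(1+C\eta^2)\Out(h).$$
Thus $\Out-\In\ge-C\eta^2\In$. By \eqref{eq:split}, the real and imaginary parts each contribute at least $-C\eta N(y)$. This proves the lemma for balanced $y$.

Since $\im f$ is a multiple of $\one$, it remains to show that for unbalanced $y$,
$$(\Out-\In)(\one)=\sum_i\frac1{\pi_i+\delta}-d\sum_{k\in\mathcal N}p_k\ge c .$$
Here $\In(\one)\le d(d+1)/\eta$. Let $\eta'=\eta/(4(d+1)^2)$, which is at least $\delta$ for small $\eta$. If some $\pi_i\le\eta'$, then $\Out(\one)\ge2(d+1)^2/\eta$ and we are done. Otherwise \eqref{eq:param} gives
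$$\Out(\one)\ge\sum_i\frac1{\pi_i}-C\eta,\qquad\In(\one)\le e^{-2\sigma}\In(\one)+C\eta\le\frac{d^2}{\mu^2}\sum_k\pi_k+C\eta .$$
The difference of the main terms is
$$\frac1\mu\sum_kW_k\Big(\sum_{i\ne k}\frac1{W_i}-\frac{d^2}{w-W_k}\Big)
=\frac1\mu\sum_k\frac{W_k}{w-W_k}\sum_{\substack{i<j\\ i,j\ne k}}\frac{(W_i-W_j)^2}{W_iW_j}.$$
Keep one term, in which $\{W_i,W_j\}=\{W_{\max},W_{\min}\}$ and $k$ is any third index. As $W_k\ge W_{\min}$ and $w-W_k\le dW_{\max}$, this term is at least $(1-W_{\min}/W_{\max})^2/(d\mu)\ge1/(25d\mu)$. For small $\eta$ the claim follows.
\end{proof}

The two lemmas give a surplus at every unbalanced vertex. We now pass part of it to the neighbors.

\begin{proof}[Proof of Proposition \ref{prop:flow}]
Let $c_0$ be the smaller of the two constants $c$ in Lemmas \ref{lem:parent} and \ref{lem:noparent}, and let $\lambda_*=\min(1,\min_{\lambda\in I}|\lambda|)$. Put
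$$\tau=\frac{c_0}{2(d+1)},\qquad\tau'=\frac{\tau\lambda_*^2}{8(d+1)^2}.$$
Let $a(x)=\tau'$ if $x$ is a balanced vertex of $\Omega$, and $a(x)=\tau g(x)$ for every other vertex. On the edges meeting $\Omega$ define
$$J_1(x,y)=J_0(x,y)+a(y)u(y)^2-a(x)u(x)^2 .$$
Then for $y\in\Omega$,
$$\dv J_1(y)=\dv J_0(y)-(d+1)a(y)u(y)^2+T(y),\qquad T(y):=\sum_{z\sim y}a(z)u(z)^2 .$$
By \eqref{eq:g1}, $N(y)\le C(g(y)u(y)^2+T(y))$. Until the last paragraph of the proof we assume $r(y)=0$.

Suppose $y$ is balanced. By Lemma \ref{lem:weights} and \eqref{eq:g1}, $T(y)\ge\frac\tau4\sum_{z\sim y}u(z)^2$. The eigenvalue equation gives
$$\lambda^2u(y)^2\le(d+1)\sum_{z\sim y}u(z)^2 .$$
Hence $(d+1)\tau'u(y)^2\le T(y)/2$ and $M(y)\le CT(y)$. This is the step that needs $\lambda\ne0$. If $\eta$ is small, Lemma \ref{lem:noparent} now gives $\dv J_1(y)\ge cM(y)$.

If $y$ is not balanced, then $(d+1)a(y)=c_0g(y)/2$. For small $\eta$ the term $C\eta N(y)$ is again absorbed, and we obtain
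\begin{align}
\dv J_1(y)&\ge c\big(u(y)^2+N(y)\big)&&\text{if $y$ has no parent,}\label{eq:A}\\
\dv J_1(y)&\ge c\Big(g(y)u(y)^2+T(y)+\sum_i|e_i|^2\Big)-C\delta^{-2}\sigma PM(y)&&\text{if $y$ has a parent.}\label{eq:B}
\end{align}

We now fix $\eta$, and with it $\delta$ and $\sigma_0$. From here on constants may depend on them. Let $J=\delta J_1$ on the edges meeting $\Omega$, and $J=0$ elsewhere. Each $J(x,y)$ is a quadratic form in $u(x),u(y)$ whose coefficients are bounded and do not depend on $u$. This gives the bound on $|J|$, and also $D=O(M)$. Note that \eqref{eq:wave} holds trivially, for any ordering, whenever $D\ge cM$. So balanced vertices are settled.

If $y$ is unbalanced and has no parent, the definition of $J_0$ shows directly that
$$\dv J_1(y)\ge\eta\sum_i|f_i|^2-C\big(u(y)^2+N(y)\big).$$
As $\sum_i|f_i|^2\asymp M$, combining this with \eqref{eq:A} gives $\dv J(y)\ge cM$. So this case is settled too.

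Suppose $y$ has a parent $z_0$. From $f_i=e_i+(b_i/b)F$ and $|F|^2=d\,q(z_0,y)$ we get $M\le C(u(y)^2+u(z_0)^2+\sum_i|e_i|^2)$. By \eqref{eq:g2}, the large bracket in \eqref{eq:B} is therefore at least $cP^2M$. The inequality of arithmetic and geometric means absorbs the term in $\sigma PM$ at the cost of $C\sigma^2M$. So for large $C_1$,
\begin{equation}\label{eq:D}
D\ge c\Big(P^2M+T(y)+\sum_i|e_i|^2\Big).
\end{equation}
If $P>\eta/\mu^2$, then $D\ge cM$ and we are done. Otherwise all the edges $(y,z_i)$ with $i\ge1$ are steep. Since $b_i/b=1/d+O(P)$,
$$u(z_i)-\frac{\lambda u(y)-u(z_0)}d=f_i-\frac Fd=e_i+O(P\sqrt M)=O(\sqrt D).$$
In particular $q(y,z_i)=|f_i|^2=q(z_0,y)/d+O(\sqrt{DM})$. On each of the steep edges $(z_0,y)$ and $(y,z_i)$ we have $p=O(P)$, so that
$$\delta J_0=q+O(PM),\qquad J-\delta J_0=O(P^2M+T(y)).$$
By \eqref{eq:D} both errors are $O(\sqrt{DM})$. This proves \eqref{eq:wave}.

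Finally let $r(y)$ be arbitrary, and note that $|r(y)|\le C\sqrt M$. Subtract $r(y)$ from the value of $u$ at one neighbor of $y$. The new function satisfies the eigenvalue equation at $y$, so the above applies to it. Call its quantities $\tilde D$ and $\tilde M$, where $\tilde M\le CM$. The modification changes the values of $J$ and $q$ at $y$ by $O(|r(y)|\sqrt M)$. After enlarging $C_1$ in the definition of $D$, we thus have $D\ge\tilde D+|r(y)|\sqrt M$. Hence $D\ge0$ and $|r(y)|=O(\sqrt D)$, and \eqref{eq:wave} carries over to $u$.
\end{proof}

\section{The level sets of an eigenvector}\label{sec:levels}
Let $u$ be a unit vector in $\ell_2(V)$, so that $M\le1$ and $\sum_yM(y)=d+2$. Define
$$\ell(y)=\log\frac1{M(y)},\qquad\Omega_t=\{y:\ell(y)\le t\},\qquad m(t)=\|u_{\Omega_t}\|_2^2 .$$
Then $|\Omega_t|\le(d+2)e^t$.

\begin{prop}\label{prop:levels}
Let $\lambda\in I$ and $L\ge1$, and let $\Delta$ exceed a suitable constant. Suppose that $\rho(\Omega_{L+2\Delta})<\sqrt d\,e^\sigma$ with $0<\sigma\le\sigma_0$. Put $\mathcal E=\sigma^2+\|Au-\lambda u\|_2$ and $\Phi=1/\Delta+\mathcal E$. Then:
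\begin{enumerate}
\item $|\Omega_t|\le C\Phi e^t$ for $0\le t\le L$.
\item There is a nondecreasing convex function $h$ on $[0,L]$ with $h(0)=0$ and
$$|m(t)-h(t)|\le C(\sqrt\Phi+L\mathcal E)\qquad(0\le t\le L).$$
\end{enumerate}
\end{prop}
\begin{proof}
Apply Proposition \ref{prop:flow} with $\Omega=\Omega_{L+2\Delta}$. Write $q_y=q(z_0,y)$ for the quantity in \eqref{eq:wave}, and note that $|J(y,z)|\le C_0\min(M(y),M(z))$.

\medskip\noindent\textbf{The total divergence.}
For $t\le L+2\Delta$ let
$$X(t)=\sum_{y\in\Omega_t}\dv J(y),\qquad Y(t)=\sum_{y\in\Omega_t}D(y).$$
The function $Y$ is nonnegative and nondecreasing, and $|X-Y|\le C\mathcal E$ by Cauchy--Schwarz. Since $X(t)$ is the sum of $J$ over the edges leaving $\Omega_t$,
$$\int_0^{L+2\Delta}|X(t)|\,dt\le C_0\sum_y\ \sum_{\substack{z\sim y\\0<M(z)<M(y)}}M(z)\log\frac{M(y)}{M(z)}\le C .$$
Averaging over $t\in[L+\Delta,L+2\Delta]$ and writing $Z=\Omega_{L+\Delta}$, we get
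\begin{equation}\label{eq:total}
\sum_{y\in Z}D(y)\le C\Phi,\qquad\text{and hence}\qquad\sum_{y\in Z}\sqrt{D(y)M(y)}\le C\sqrt\Phi .
\end{equation}

Call $y\in Z$ \emph{good} if $D(y)\le c_1M(y)$, where $c_1$ is a small constant, and \emph{bad} otherwise. By \eqref{eq:total}, the sum of $M$ over the bad vertices is $O(\Phi)$. The last relation in \eqref{eq:wave} gives $M(y)\le C(q_y+D(y))$. So if $c_1$ is small enough, every good vertex satisfies
\begin{equation}\label{eq:good}
j_y:=J(z_0,y)\asymp q_y\asymp M(y),\qquad cM(y)\le J(y,z_i)\le\tfrac23j_y\quad(1\le i\le d).
\end{equation}

\medskip\noindent\textbf{The mass of one level.}
Let $\xi\ge C_0e^{-L-\Delta}$. Every edge with $|J|\ge\xi$ has both endpoints in $Z$, so by antisymmetry
\begin{equation}\label{eq:zero}
\sum_{y\in Z}\ \sum_{z\sim y}J(y,z)\,\one\big[|J(y,z)|\ge\xi\big]=0 .
\end{equation}
The bad vertices contribute $O(\Phi)$. At a good vertex, \eqref{eq:good} shows that the inner sum is zero if $j_y<\xi$, equals $-j_y$ if $\xi\le j_y<\frac32\xi$, and is at most $\dv J(y)\le D(y)$ otherwise. Hence the sum of $j_y$ over the good vertices with $\xi\le j_y<\frac32\xi$ is $O(\Phi)$. The good vertices with $t\le\ell(y)\le t+1$ are covered by $O(1)$ such ranges with $\xi\asymp e^{-t}$. Since $\Delta$ is large, we conclude that
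\begin{equation}\label{eq:level}
\sum_{y:\ t\le\ell(y)\le t+1}M(y)\le C\Phi\qquad(0\le t\le L+\Delta/2).
\end{equation}
This sum has at most $C\Phi e^{t+1}$ terms. Summing a geometric series gives the first assertion.

\medskip\noindent\textbf{Integrating the flux.}
For $y\in Z$ and $s\in\R$ let
$$\chi_y(s)=\sum_{z\sim y}J(y,z)\Big(\one[s\ge\ell(y)]-\one\big[|J(y,z)|\ge e^{-s}\big]\Big).$$
By \eqref{eq:zero}, $\sum_{y\in Z}\chi_y(s)=X(s)$ for $s\le L$. Moreover,
$$\int_\R\chi_y(s)\,ds=\sum_{z\sim y}J(y,z)\log\frac{M(y)}{|J(y,z)|}=q_y\log d+O\big(\sqrt{D(y)M(y)}\big).$$
For a bad vertex the last equality holds because all terms are $O(M(y))$. For a good vertex it follows from \eqref{eq:wave} and \eqref{eq:good}, as $x\log(M/x)$ has bounded derivative for $x\asymp M$.

Let $0\le t\le L$. For $s\ge\ell(y)$ we have $|\chi_y(s)|\le(d+1)e^{-s}$. So the integrals $\int_t^\infty|\chi_y|$ over $y\in\Omega_t$ sum to $O(|\Omega_t|e^{-t})=O(\Phi)$. Also $\chi_y=O(M(y))$, and $\chi_y(s)=0$ for $s<\ell(y)-\log C_0$. So by \eqref{eq:level}, the integrals $\int_{-\infty}^t|\chi_y|$ over $y\in Z\setminus\Omega_t$ sum to $O(\Phi)$. With \eqref{eq:total} this gives
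\begin{equation}\label{eq:flux}
\int_0^tX(s)\,ds=\log d\sum_{y\in\Omega_t}q_y+O(\sqrt\Phi+\Phi).
\end{equation}

\medskip\noindent\textbf{From flux to mass.}
Define a flow $K$ by setting $K(x,y)=\frac12(u(x)^2/d-u(y)^2)$ when $J(x,y)>0$, and $K=0$ where $J=0$. At a good vertex, \eqref{eq:good} and \eqref{eq:wave} give
\begin{align*}
\dv K(y)&=u(y)^2-\frac{u(z_0)^2}{2d}-\frac{(\lambda u(y)-u(z_0))^2}{2d}+O(\sqrt{DM})\\
&=2\sin^2\theta\;u(y)^2-q_y+O(\sqrt{DM}).
\end{align*}
At a bad vertex the same formula holds trivially. Sum it over $\Omega_t$. On an edge $(y,z)$ leaving $\Omega_t$ we have $|K|\le M(z)\le e^{-t}$, so the left side sums to $O(|\Omega_t|e^{-t})=O(\Phi)$. Comparing with \eqref{eq:flux}, and replacing $X$ by $Y$, we find
$$2\sin^2\theta\,\log d\cdot m(t)=\int_0^tY(s)\,ds+O(\sqrt\Phi+L\mathcal E).$$
As $Y$ is nonnegative and nondecreasing, the second assertion follows.
\end{proof}

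We can now prove all the upper bounds stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\zeta$ is small. Let $R=\log n$, $\Delta=R^{3/4}$ and $L=R-3\Delta$, and take $u=v$. Then $|\Omega_{L+2\Delta}|\le(d+2)ne^{-\Delta}$. By Lemma \ref{lem:growth}, Proposition \ref{prop:levels} applies with $\mathcal E=\sigma^2=O(\eps+R^{-3/2}\log^2R)$. It gives $|m-h|\le C\zeta$ on $[0,L]$. In particular $h(L)\le1+C\zeta$, so convexity yields
\begin{equation}\label{eq:m}
m(t)\le t/L+C\zeta\qquad(0\le t\le L).
\end{equation}
We have $|\Omega_{\alpha R-\Delta}|\le n^\alpha$, and $v^2\le e^{-t}$ outside $\Omega_t$. Therefore
\begin{equation}\label{eq:sandwich}
m(\alpha R-\Delta)\le\Pi_v(\alpha)\le m(\alpha R+\Delta)+e^{-\Delta}.
\end{equation}
If $\alpha R+\Delta\le L$, then \eqref{eq:m} gives $\Pi_v(\alpha)\le\alpha+C\zeta$. Otherwise $\alpha>1-4R^{-1/4}$, and the same bound is trivial. This is the first claim.

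Since $v^2\le M$, the entropy is at least
$$\sum_yv(y)^2\ell(y)\ge\int_0^L(1-m(t))\,dt\ge(\tfrac12-C\zeta)R,$$
which is the second claim.

Finally, $h$ is convex and nondecreasing with $0\le h\le2$, so it is $2/(L-t)$-Lipschitz on $[0,t]$. Hence \eqref{eq:sandwich} gives $\Pi_v(\alpha)=h(\alpha R)+o(1)$ for each fixed $\alpha<1$ as $\zeta\to0$. A pointwise limit of profiles is thus convex on $[0,1)$ and vanishes at $0$. It takes its largest value at $\alpha=1$, so it is convex on $[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quasi}]
Let $s_1\ge s_2\ge\cdots$ be the values of $u^2$. Suppose Proposition \ref{prop:levels} applies. If $s_j\ge e^{-L}$, then $j\le|\Omega_{\log(1/s_j)}|\le C\Phi/s_j$. Hence $s_j\le\max(C\Phi/j,e^{-L})$ for all $j$, and so
\begin{equation}\label{eq:weak}
\|u_S\|_2^2\le C\Phi\log(2|S|)+|S|e^{-L},\qquad\|u\|_p^p\le C_p\Phi^{p/2}+e^{-(p-2)L/2}.
\end{equation}
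If $G$ is finite, we may assume that $n$ is large, $\eps$ is small and $|S|\le n^{1/4}$, since the claims are otherwise trivial. Take $L=\frac12\log n$ and $\Delta=\frac18\log n$. Lemma \ref{lem:growth} allows $\sigma^2=O(\eps+1/\log n)$. Then $\Phi=O(\Psi)$, and \eqref{eq:weak} gives the theorem.

If $G$ is infinite, Lemma \ref{lem:growth} gives $\rho(\Omega)\le\sqrt d$ for every finite $\Omega$. So we may let $\sigma\to0$ and $L,\Delta\to\infty$ in \eqref{eq:weak}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ac}]
Let $\nu_x$ be the spectral measure of a vertex $x$, and let $\Lambda\subset I$ be a closed interval with $\nu_x(\Lambda)>0$. Let $u$ be the normalized spectral projection of $\one_{\{x\}}$ to $\Lambda$. Then $u(x)^2=\nu_x(\Lambda)$, and $\|Au-\lambda u\|_2\le|\Lambda|$ for $\lambda\in\Lambda$. Theorem \ref{thm:quasi} with $S=\{x\}$ gives $\nu_x(\Lambda)\le C|\Lambda|$. As $I$ is arbitrary, the singular part of $\nu_x$ is supported on $\{0,\pm2\sqrt d\}$.

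Suppose that $\pm2\sqrt d$ has an eigenvector $u\in\ell_2$. Then $h=|u|$ maximizes the Rayleigh quotient, so $Ah=2\sqrt d\,h$. Given a directed edge $(x,y)$, put $a_0=h(x)$, and let $a_j$ be the average of $h$ over the ends of the nonbacktracking walks of length $j$ that start with $(x,y)$. Then $2\sqrt d\,a_j=a_{j-1}+da_{j+1}$, so $d^{j/2}a_j$ is an affine function of $j$. Being nonnegative, it is nondecreasing, and thus $h(x)\le\sqrt d\,h(y)$. On the other hand,
$$\sum_{xy\in E}\big(\sqrt d\,h(y)-h(x)\big)\big(\sqrt d\,h(x)-h(y)\big)=\frac{d+1}2\langle h,Ah\rangle-\sqrt d\,(d+1)\|h\|_2^2=0 ,$$
so every term vanishes. All neighbors of a vertex $x$ maximizing $h$ therefore have value $h(x)/\sqrt d$. The eigenvalue equation at $x$ then reads $d+1=2d$, a contradiction.
\end{proof}

The eigenvalue $0$ can occur. Attach infinite trees to $K_{2,d+1}$ to make it $(d+1)$-regular, and let $x,x'$ be the two vertices of its smaller side. Then $A(\one_{\{x\}}-\one_{\{x'\}})=0$. The positive function equal to $1$ at $x,x'$ and to $2d^{1-j/2}/(d+1)$ at distance $j\ge1$ from them satisfies $Ah=2\sqrt d\,h$. So the graph is Ramanujan by the Schur test.

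Remark \ref{rem:edge} follows by compactness. If it failed, we could root each graph at a vertex where $|v|$ is bounded below, and pass to a subsequence along which the rooted graphs, the eigenvectors and the eigenvalues converge locally. The limit graph is infinite and satisfies $\langle h,Ah\rangle\le2\sqrt d\,\|h\|_2^2$ for finitely supported $h$, so it is Ramanujan. It has a nonzero $\ell_2$ eigenvector with nonzero eigenvalue, contrary to Theorem \ref{thm:ac}.

\section{The construction}\label{sec:construction}
The extremal graphs consist of two trees whose leaves are joined by a $d$-regular bipartite graph. To make them Ramanujan, we grow the trees from the leaves towards the roots, one covering at a time. Recall that the \emph{new} eigenvalues of a covering are those on the functions that sum to zero on every fiber. We use the following extension of a theorem of Marcus, Spielman and Srivastava \cite{MSS}.

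\begin{theorem}[\cite{HPS}]\label{thm:hps}
For every $s\ge2$, every finite connected bipartite graph has an $s$-sheeted covering whose new eigenvalues are bounded in absolute value by the spectral radius of the universal cover.
\end{theorem}

For a graph of maximum degree at most $d+1$, this spectral radius is at most $2\sqrt d$.

We define connected bipartite graphs $H_k$ inductively. The graph $H_k$ consists of two rooted trees of depth $k$, in which every non-leaf has $d$ children, together with a $d$-regular bipartite graph between their sets of leaves. In $H_1$ the leaves are joined by $K_{d,d}$.

Given $H_k$, let $\tilde H$ be an $s$-sheeted covering from Theorem \ref{thm:hps}. Each of the two trees lifts to $s$ disjoint copies. On each side, add a new root and join it to the $s$ copies of the old root. For $s=d$ the result is $H_{k+1}$. For $s=d+1$ it is a connected $(d+1)$-regular bipartite graph, which we call $G_{k+1}$.

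A function on one of these graphs is \emph{radial} if it is constant on each level of each of the two trees. The radial functions form an invariant subspace for $A$.

\begin{lemma}\label{lem:ram}
For every $k\ge2$, all eigenvalues of $G_k$ other than $\pm(d+1)$ lie in $[-2\sqrt d,2\sqrt d]$.
\end{lemma}
\begin{proof}
We first show by induction that in both $H_k$ and $G_k$, the operator $A$ has norm at most $2\sqrt d$ on the orthogonal complement of the radial functions. In $H_1$ it vanishes there. A function in this complement for $H_{k+1}$ or $G_{k+1}$ is zero at each new root and sums to zero over that root's neighbors. So $A$ acts on it as the adjacency matrix of $\tilde H$. As a space of functions on $\tilde H$, the complement is the orthogonal sum of two invariant subspaces: the pullback of the complement for $H_k$, and the functions with zero sum on every fiber. The induction hypothesis handles the first, and Theorem \ref{thm:hps} the second.

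Next split the radial functions on $G_k$ into those that are even and odd under exchanging the two sides. In the orthonormal basis indexed by the levels $0,\dots,k$, the two parts of $A$ are
$$\mathcal T\pm d\,\mathbf e_k\mathbf e_k^{\mathsf T},$$
where $\mathcal T$ is symmetric and tridiagonal, with zero diagonal and off-diagonal entries $\sqrt{d+1},\sqrt d,\dots,\sqrt d$. The matrix $\mathcal T$ is the radial part of the adjacency matrix of a finite tree of maximum degree $d+1$, so $\|\mathcal T\|\le2\sqrt d$. By interlacing, each rank one perturbation has at most one eigenvalue outside $[-2\sqrt d,2\sqrt d]$. These two eigenvalues are accounted for by $\pm(d+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Here constants may depend on $\lambda$. The graph $G_k$ has $n\asymp d^k$ vertices. Deleting the first and last rows and columns of $\mathcal T+d\,\mathbf e_k\mathbf e_k^{\mathsf T}$ leaves a matrix with eigenvalues $2\sqrt d\cos(j\pi/k)$ for $0<j<k$. By interlacing, $G_k$ has an even radial unit eigenvector $v$ with eigenvalue $2\sqrt d\cos\theta=\lambda+O(1/k)$.

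Let $a_0,\dots,a_k$ be its coordinates, so that $a_j^2$ is the mass of $v$ on level $j$ of the two trees. After multiplying $a_0$ by $\sqrt{(d+1)/d}$, the eigenvalue equation reads $a_{j-1}+a_{j+1}=2\cos\theta\;a_j$ for $0<j<k$. Its solutions are multiples of $\cos(j\theta+\varphi)$. As $\sin\theta$ is bounded away from zero,
$$\sum_{j\le i}a_j^2=\frac ik+O\Big(\frac1k\Big)\qquad(0\le i\le k).$$
The levels up to $i$ contain $\asymp d^i$ vertices, so $\Pi_v(\alpha)\ge\alpha-O(1/k)$. Theorem \ref{thm:main} gives the matching upper bound. The entropy of $v$ is
$$\sum_ja_j^2\big(j\log d+O(1)-\log a_j^2\big)=\tfrac12\log n+O(\log k).$$
This settles $\beta=0$. Taking $i=k-\lceil\sqrt k\rceil$ also shows that $v$ has mass $1-o(1)$ on $o(n)$ vertices.

For $\beta>0$, apply Theorem \ref{thm:hps} to $G_k$ with $s=\lceil n^{\beta/(1-\beta)}\rceil$. The covering is a bipartite Ramanujan graph on $n'=ns$ vertices, with $s=(n')^{\beta+o(1)}$ and $n=(n')^{1-\beta+o(1)}$. The normalized pullback of $v$ is an eigenvector, and its $ts$ largest squared entries have the same sum as the $t$ largest squared entries of $v$. Its profile therefore tends to $\max(\alpha-\beta,0)/(1-\beta)$.
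\end{proof}

\end{document}
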